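\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3.4cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Hom}{Hom}
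\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Finite orbits below the cohomological dimension]{Finite orbits of $\SL_n$ over number rings below the virtual cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every action of $\SL_n(\bbZ)$ on a contractible simplicial complex of dimension less than $\binom n2$ has a finite orbit. The bound is optimal. This answers a question of Bader, Bader, Bader and Sauer, who obtained finite orbits in dimensions less than $n-1$. More generally, for every number field $K$ and every $n\geq 3$, an arithmetic subgroup of $\SL_n(K)$ has a finite orbit on every acyclic complex of dimension less than its virtual cohomological dimension. The same holds for Hilbert modular groups. Acyclicity may be taken over any field.
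\end{abstract}

\maketitle

\section{Introduction}

This paper is about the dimension an arithmetic group needs in order to act non-trivially on a contractible complex. For a group $\Gamma$, let $d(\Gamma)$ be the least dimension of a contractible simplicial complex on which $\Gamma$ acts without a finite orbit.

We begin with $\SL_n(\bbZ)$. Proper actions give an upper bound.

\begin{theorem}[\cite{BorelSerre}, \cite{Ash}]
The virtual cohomological dimension of $\SL_n(\bbZ)$ is $\binom n2$, and the group acts properly on a contractible complex of that dimension.
\end{theorem}

The following question asks how much can be saved by allowing arbitrary stabilizers of infinite index.

\begin{question}[{\cite[Question~1.2]{BBBS}}]\label{ques}
What is $d(\SL_n(\bbZ))$?
\end{question}

For $n\geq3$, Serre's property FA \cite{Serre} gives $d\geq2$. Farb \cite{Farb} proved that $\SL_n(\bbZ)$ has a fixed point on CAT(0) complexes of dimension at most $n-2$, and Fr\k{a}czyk and Lowe \cite{FL} obtained fixed point theorems for cocompact lattices using minimal submanifolds. For general contractible complexes, the best lower bound we know of is the real rank. It was deduced from the vanishing of cohomology with $L^1$-coefficients.

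\begin{theorem}[Bader--Bader--Bader--Sauer, {\cite[Theorems~1.5 and~1.15]{BBBS}}]\label{thm:BBBS}
If $\Gamma$ is an irreducible lattice in a connected semisimple Lie group $G$ with property (T), finite center and no compact factors, then $d(\Gamma)\geq\rank(G)$. In particular, $d(\SL_n(\bbZ))\geq n-1$.
\end{theorem}

The gap between $n-1$ and $\binom n2$ is left open in \cite{BBBS} for every $n\geq3$. We close it.

\begin{theorem}\label{thm:SLnZ}
Every action of $\SL_n(\bbZ)$ on a contractible simplicial complex of dimension less than $\binom n2$ has a finite orbit. Hence $d(\SL_n(\bbZ))=\binom n2$.
\end{theorem}

In particular, $\SL_3(\bbZ)$ has a finite orbit on every contractible $2$-complex, which is the case singled out in \cite{BBBS}.

The proof does not use torsion, and it works over number rings. Let $K$ be a number field of degree $e$, let $\cO$ be its ring of integers, and let $r$ be the rank of $\cO^\times$. By \cite{BorelSerre}, the virtual cohomological dimension of $\SL_n(\cO)$ is
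\[
\nu=e\binom n2+r(n-1).
\]
The following is our main result.

\begin{theorem}\label{thm:main}
Assume that $n\geq3$, or that $n=2$ and $K$ is totally real. Let $\Gamma<\SL_n(K)$ be commensurable with $\SL_n(\cO)$, and let $k$ be any field. Then every action of $\Gamma$ on a $k$-acyclic simplicial complex of dimension less than $\nu$ has a finite orbit. Moreover, $d(\Gamma)=\vcd(\Gamma)=\nu$.
\end{theorem}

No local finiteness or cocompactness is assumed. For $n\geq3$, the bound given by Theorem~\ref{thm:BBBS} is $(r+1)(n-1)$. For $n=2$ that theorem does not apply, since property~(T) fails. Some hypothesis is needed for $n=2$, see Remark~\ref{rem:scope}.

The proof also gives a covering theorem for the locally symmetric space.

\begin{corollary}\label{cor:cover}
Let $\Gamma$ be as in Theorem~\ref{thm:main} and torsion-free, and let $M$ be the associated locally symmetric space. Suppose that $M$ is covered by connected open sets, with each point lying in at most $\nu$ of them. Then for one of these sets $U$, the image of $\pi_1(U)$ has finite index in $\Gamma$.
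\end{corollary}

The difficulty in Question~\ref{ques} is that the stabilizers may be Zariski dense subgroups of infinite index, about which little is known. We therefore want to pass to the upper triangular subgroup of $\Gamma$, which is polycyclic of Hirsch length $\nu$. This subgroup may well have a fixed point, so the complex has to be changed first. We do so by \emph{splitting}: a vertex whose stabilizer preserves a flag is replaced by one copy for each opposite flag. Splitting keeps the dimension and shrinks the stabilizers. It destroys acyclicity, but it preserves a weaker property, which we call being \emph{essential}.

Several ingredients come from earlier work. The criterion that an action on an acyclic complex $X$ forces $H^j(\Gamma,C_j(X))\neq0$ for some $j$ is the uncompleted form of \cite[Theorem~6.4]{BBBS}. Splitting rests on Borel--Serre duality and on Reeder's decomposition of the Steinberg module \cite{Reeder}. Zhao \cite{Zhao} recently combined these two tools to prove that $H^1(\Gamma,k[\Gamma/H])$ vanishes for solvable subgroups $H$ of higher rank lattices. Pairs of opposite flags also appear in \cite[\S5]{BBBS}, in the form of the opposition complex, where they serve a different purpose.

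\subsection*{The structure of the paper}
In \S\ref{sec:prelim} we introduce essential complexes and collect what we need about the Steinberg module and about transvections. In \S\ref{sec:split} we develop splitting. The main argument is in \S\ref{sec:main}. There we split along a chain of parabolic subgroups and reach a contradiction by counting Hirsch lengths. The statements of the introduction are deduced in \S\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

We fix notation in \S\ref{subsec:conv}. The homological tools are in \S\ref{subsec:ess} and \S\ref{subsec:St}, and the arithmetic ones are in \S\ref{subsec:trans}.

\subsection{Conventions}\label{subsec:conv}
The fields $K$ and $k$ are fixed. The symbols $\dim$ and $\codim$, applied to vector spaces, refer to dimension \emph{over $\bbQ$}. Throughout \S\ref{sec:prelim} and \S\ref{sec:split}, $E$ is a $K$-vector space with $\dim_KE=m\geq2$. A subgroup of $\SL(E)$ is \emph{arithmetic} if it is commensurable with $\SL_m(\cO)$ in some, equivalently every, basis.

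A \emph{flag} is a chain, possibly empty, of proper non-zero subspaces of $E$. We use both $K$-flags and $\bbQ$-flags. Two $K$-flags $P_1\subsetneq\dots\subsetneq P_p$ and $B_1\supsetneq\dots\supsetneq B_p$ are \emph{opposite} if $E=P_i\oplus B_i$ for all $i$. The empty flag is its own unique opposite.

A \emph{$G$-complex} is a finite-dimensional simplicial complex with a simplicial action of a group $G$. It is \emph{nested} if the stabilizers of the vertices of each simplex are totally ordered by inclusion. The second barycentric subdivision of any $G$-complex is nested. We write $C_*(Y)$ for the oriented chain complex of $Y$ over $k$, and $h(G)$ for the Hirsch length of a polycyclic group $G$.

\subsection{Essential complexes}\label{subsec:ess}
Let $L_*\to k$ be a projective resolution over $kG$. For a bounded chain complex $C$ of $kG$-modules, the hypercohomology group $\bbH^0(G,C)$ consists of the homotopy classes of chain maps $L_*\to C$. If $C$ is concentrated in degree $j$, it equals $H^j(G,C_j)$.

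\begin{definition}
A $G$-complex $Y$ is \emph{$G$-essential} if the augmentation induces a surjection $\bbH^0(G,C_*(Y))\to H^0(G,k)=k$. Equivalently, there is a $kG$-chain map $L_*\to C_*(Y)$ that commutes with the augmentations.
\end{definition}

The following facts are immediate, and we use them freely. A $k$-acyclic $G$-complex is essential, and the empty complex is not. A $G$-essential complex is essential for every subgroup of $G$. If $Y$ is essential, then so is its barycentric subdivision, and so is the target of any equivariant simplicial map defined on $Y$.

\begin{lemma}\label{lem:poly}
Let $G$ be a torsion-free polycyclic group, $Y$ a $G$-essential complex and $Y'\subset Y$ an invariant subcomplex. Assume that for all $j$, the stabilizer $S$ of every $j$-simplex outside $Y'$ satisfies $h(G)-h(S)>j$. Then $Y'$ is $G$-essential. In particular, $Y'\neq\emptyset$.
\end{lemma}

\begin{proof}
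The module $C_j(Y,Y')$ is a direct sum of modules induced from sign characters of such stabilizers $S$. The group $G$ satisfies Poincar\'e duality in dimension $h(G)$. By duality and Shapiro's lemma, $H^j(G,C_j(Y,Y'))$ is a direct sum of homology groups of the groups $S$ in degree $h(G)-j>h(S)$. So it vanishes. Induction over the skeleta gives $\bbH^0(G,C_*(Y,Y'))=0$. Hence $\bbH^0(G,C_*(Y'))\to\bbH^0(G,C_*(Y))$ is onto.
\end{proof}

\subsection{The Steinberg module}\label{subsec:St}
The Tits building of $E$ is the complex of $K$-flags, and $\St=\St(E)$ is its module of reduced $(m-2)$-cycles over $k$. By the Solomon--Tits theorem, the classes of the apartments containing a given complete flag form a basis of $\St$, see \cite[Chapter~4]{AB}. For opposite $K$-flags $P$ and $B$, let $\St(P,B)$ be the span of the classes of the apartments containing both. The next lemma is a form of \cite[Proposition~1.1]{Reeder}.

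\begin{lemma}\label{lem:reeder}
For every $K$-flag $P$ we have $\St=\bigoplus_B\St(P,B)$, where $B$ runs over the flags opposite to $P$.
\end{lemma}

\begin{proof}
Extend $P$ to a complete flag $C$. An apartment containing $P$ contains exactly one flag opposite to $P$. So the subspaces $\St(P,B)$ span, by the Solomon--Tits theorem. That theorem also shows that an element of $\St$ is determined by its coefficients at the complete flags opposite to $C$. Each such flag has exactly one subflag opposite to $P$, and it can occur in an element of $\St(P,B)$ only if this subflag is $B$. So the sum is direct.
\end{proof}

We say that a group $G$ acting $K$-linearly on $E$ is \emph{admissible} if the map $G\to\PGL(E)$ has a torsion-free polycyclic kernel and a torsion-free arithmetic image.

\begin{lemma}\label{lem:duality}
Let $G$ be admissible and let $\hat Y\to Y$ be an equivariant simplicial map of $G$-complexes. Assume that $\St\otimes C_*(\hat Y)\to\St\otimes C_*(Y)$ has a section which is a $G$-equivariant chain map. If $Y$ is $G$-essential, then so is $\hat Y$.
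\end{lemma}

\begin{proof}
The image of $G$ in $\PGL(E)$ is a duality group of type FP whose dualizing module is $\St$ twisted by a sign character \cite[\S11.4]{BorelSerre}; see \cite{PS} for the sign. The kernel is a Poincar\'e duality group. By the extension theorem \cite[Theorem~3.5]{BE}, $G$ is a duality group of type FP, of dimension $q$ say, and its dualizing module $D$ is again $\St$ twisted by a sign character.

Choose $L_*$ of finite length with finitely generated terms. Its dual $\Hom_{kG}(L_*,kG)$ is a projective resolution of $D$, shifted by $q$. This gives an isomorphism
\[
\bbH^0(G,C)\cong\bbH_q(G,D\otimes C)
\]
with hyperhomology, natural in the bounded complex $C$. The section therefore shows that $\bbH^0(G,C_*(\hat Y))\to\bbH^0(G,C_*(Y))$ is onto.
\end{proof}

\subsection{Groups with many transvections}\label{subsec:trans}
For a $K$-line $\ell\subset E$ put
\[
\fu(\ell)=\Hom_K(E/\ell,\ell)\subset\End_K(E),\qquad U(\ell)=1+\fu(\ell).
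\]
Thus $\dim\fu(\ell)=e(m-1)$. For a subgroup $\Delta<\SL(E)$, let $\fu_\Delta(\ell)$ be the $\bbQ$-span of the elements $g-1$ with $g\in\Delta\cap U(\ell)$. If $A$ is a $\Delta$-invariant $\bbQ$-subspace of $E$, then $\fu_\Delta(\ell)$ maps $A$ into $A\cap\ell$.

\begin{lemma}\label{lem:irred}
An arithmetic subgroup $\Delta<\SL(E)$ preserves no proper non-zero $\bbQ$-subspace of $E$.
\end{lemma}

\begin{proof}
We have $\fu_\Delta(\ell)=\fu(\ell)$ for all $\ell$. So an invariant subspace containing a vector $a\neq0$ contains every $K$-line other than $Ka$. These lines span $E$.
\end{proof}

\begin{lemma}\label{lem:decomp}
Let $E$ be the direct sum of $q+1$ non-zero $K$-subspaces. The elements of $\fu(\ell)$ preserving every summand form a subspace of codimension at least $eq$.
\end{lemma}

\begin{proof}
Such an element vanishes on each summand not containing $\ell$. If one summand contains $\ell$, the sum of the other $q$ embeds in $E/\ell$. If none does, the element is zero, and $m-1\geq q$.
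\end{proof}

\begin{definition}
Let $m\geq3$. A $K$-line $\ell$ is \emph{rich} for $\Delta<\SL(E)$ if $\fu_\Delta(\ell)$ has codimension less than $e$ in $\fu(\ell)$. We write $W(\Delta)$ for the sum of the rich lines.
\end{definition}

For $K=\bbQ$, being rich means that $\Delta\cap U(\ell)$ has full rank. The $K$-subspace $W(\Delta)$ is $\Delta$-invariant, increases with $\Delta$, and does not change on passing to a subgroup of finite index.

\begin{lemma}\label{lem:gen}
Let $m\geq3$ and let $\Delta$ be contained in an arithmetic subgroup of $\SL(E)$. If $W(\Delta)=E$, then $\Delta$ is arithmetic.
\end{lemma}

\begin{proof}
Choose a basis whose coordinate lines $\ell_1,\dots,\ell_m$ are rich, and write $x_{ij}(a)$ for the elementary matrices. For $i\neq j$, let $M_{ij}\subset K$ be the $\bbQ$-span of $\{a\mid x_{ij}(a)\in\Delta\}$. Let $M'_{ij}\supset M_{ij}$ be the set of $(i,j)$-entries of elements of $\fu_\Delta(\ell_i)$. Richness gives $M_{ij}\neq0$. Taking commutators of elements of $U(\ell_i)$ with the matrices $x_{jl}(a)$, we get
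\[
M'_{ij}\,M_{jl}\subset M_{il}\qquad\text{for distinct }i,j,l.
\]
Hence $\dim M_{ij}\leq\dim M'_{ij}\leq\dim M_{il}$ and $\dim M_{jl}\leq\dim M_{il}$. By symmetry, all the spaces $M_{ij}$ and $M'_{ij}$ have the same dimension $\delta$. From
\[
e(m-2)<\dim\fu_\Delta(\ell_1)\leq(m-1)\delta
\]
we get $2\delta>e$. If a non-zero $\bbQ$-linear form $\eta$ on $K$ vanished on $M_{il}$, then $M_{ij}$ and $M_{jl}$ would be orthogonal for the non-degenerate form $\eta(ab)$, contradicting $2\delta>e$. So $\delta=e$.

Thus there is an integer $a\geq1$ such that $\Delta$ contains $x_{ij}(a\cO)$ for all $i\neq j$. For $m\geq3$ these subgroups generate a subgroup of finite index in $\SL_m(\cO)$, by \cite{Tits} and \cite{BMS}; see also \cite{Nica}.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $m\geq3$, let $\Delta<\SL(E)$, and assume that $W=W(\Delta)\neq E$. If $A$ is a $\Delta$-invariant $\bbQ$-subspace with $\codim A\geq e$, then $\codim(A+W)\geq e$.
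\end{lemma}

\begin{proof}
We may assume that neither of $A$ and $W$ contains the other. Choose a rich line $\ell$ for which $\delta=\dim(A\cap\ell)$ is minimal. Then $\delta<e$, so some non-zero $\bbQ$-linear form $\eta$ on $\ell$ vanishes on $A\cap\ell$. The map
\[
\fu(\ell)\to\Hom_\bbQ(E/\ell,\bbQ),\qquad\varphi\mapsto\eta\circ\varphi,
\]
is injective, hence bijective. For $\varphi\in\fu_\Delta(\ell)$ the form $\eta\circ\varphi$ vanishes on $A$. Since $\ell$ is rich, $\dim(A+\ell)/\ell<e$. If $W=\ell$, we conclude that $\dim(A+W)<2e\leq e(m-1)$, as required.

Otherwise, pick a rich line $\ell'\neq\ell$ and a vector $a\in A\setminus W$. Every $\varphi\in\fu_\Delta(\ell)$ satisfies $\varphi(a)\in A\cap\ell$ and $\eta\varphi(A\cap\ell')=0$. These conditions are independent, because $Ka\oplus\ell'$ embeds in $E/\ell$. They define a subspace of codimension $e-\delta+\dim(A\cap\ell')\geq e$, which contradicts the richness of $\ell$.
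\end{proof}

\section{Splitting a complex along flags}\label{sec:split}

In this section we construct new essential complexes from old ones. The basic construction is in \S\ref{subsec:basic}. In \S\ref{subsec:Qflags} we adapt it to $\bbQ$-flags and measure its effect on stabilizers.

\subsection{The basic construction}\label{subsec:basic}
Let $G$ be admissible and let $Y$ be a $G$-complex. Suppose that a $K$-flag $P(y)$ is assigned equivariantly to each vertex $y$, in such a way that at most one non-empty flag occurs on each simplex $\sigma$. Let $P(\sigma)$ be this flag, or the empty flag if there is none.

The \emph{splitting} $\hat Y$ has as vertices the pairs $(y,B)$ with $B$ opposite to $P(y)$. Vertices $(y_i,B_i)$ span a simplex if the $y_i$ are distinct and span a simplex of $Y$, and $B_i=B_j$ whenever $P(y_i)=P(y_j)$. So the simplices above $\sigma$ correspond to the flags $B$ opposite to $P(\sigma)$. We denote them by $(\sigma,B)$. Clearly $\dim\hat Y=\dim Y$.

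\begin{proposition}\label{prop:split}
If $Y$ is $G$-essential, then so is $\hat Y$.
\end{proposition}

\begin{proof}
For $z\in\St$, write $z=\sum_Bz_{P,B}$ according to Lemma~\ref{lem:reeder}. For an oriented simplex $\sigma$ of $Y$, put
\[
s(z\otimes\sigma)=\sum_Bz_{P(\sigma),B}\otimes(\sigma,B).
\]
The sum is finite, and $s$ is an equivariant section of $\St\otimes C_*(\hat Y)\to\St\otimes C_*(Y)$. Let $\tau$ be a codimension one face of $\sigma$. If $P(\tau)=P(\sigma)$, the corresponding face of $(\sigma,B)$ is $(\tau,B)$. Otherwise $P(\tau)$ is empty, the corresponding face is $(\tau,\emptyset)$ for every $B$, and the coefficients $z_{P(\sigma),B}$ add up to $z$. In both cases, the contribution of $\tau$ to $\partial s(z\otimes\sigma)$ is $s(z\otimes\tau)$, with the sign that $\tau$ has in $\partial\sigma$. So $s$ is a chain map, and Lemma~\ref{lem:duality} applies.
\end{proof}

\begin{corollary}\label{cor:remove}
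Let $m\geq3$, let $\Gamma<\SL(E)$ be a torsion-free arithmetic subgroup, and let $X$ be a $\Gamma$-essential complex without finite orbits. Then there is a nested $\Gamma$-essential complex of the same dimension in which no vertex stabilizer has a rich line.
\end{corollary}

\begin{proof}
Let $w$ be the maximum of $\dim W(\Gamma_x)$ over the vertices $x$. Subdividing does not increase $w$, so we may assume that $X$ is nested. Suppose that $w>0$. By Lemma~\ref{lem:gen}, the subspaces $W(\Gamma_x)$ are proper. Let $P(x)$ be the flag $\{W(\Gamma_x)\}$ if $\dim W(\Gamma_x)=w$, and the empty flag otherwise. Since $X$ is nested, at most one non-empty flag occurs on each simplex.

The splitting $\hat X$ is essential and has no finite orbits. If $P(x)$ is non-empty, the stabilizer of $(x,B)$ preserves two complementary non-zero $K$-subspaces, so it has no rich line by Lemma~\ref{lem:decomp}. Hence $w$ is smaller for $\hat X$, and we conclude by induction.
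\end{proof}

\subsection{Flags of rational subspaces}\label{subsec:Qflags}
Let $F$ be a $\bbQ$-flag in $E$. Let $\cB\subset\End_K(E)$ be the $\bbQ$-algebra of endomorphisms preserving every member of $F$, and let $\cJ$ be its Jacobson radical. The spaces $\cJ^iE$ are $K$-subspaces. We denote by $\rad F$ the $K$-flag formed by the proper non-zero ones. It depends $\GL(E)$-equivariantly on $F$. For $K=\bbQ$ it is just $F$.

\begin{corollary}\label{cor:Qsplit}
Let $G$ be admissible and let $Y$ be $G$-essential. Suppose that a $\bbQ$-flag $F(y)$ is assigned equivariantly to each vertex $y$, and that for adjacent vertices one of the two flags is a subflag of the other. Consider the pairs $(y,B)$ with $B$ opposite to $\rad F(y)$. Let pairs $(y_i,B_i)$ span a simplex if the $y_i$ are distinct and span a simplex, and $B_i=B_j$ whenever $F(y_i)=F(y_j)$. The resulting complex is $G$-essential.
\end{corollary}

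\begin{proof}
For each $p$, at most one flag with $p$ members occurs on a simplex. So the complex is obtained from $Y$ by successive splittings, indexed by $p=1,\dots,em-1$. The $p$-th one assigns $\rad F(y)$ to the vertices above $y$ if $F(y)$ has $p$ members, and the empty flag otherwise. Apply Proposition~\ref{prop:split} to each.
\end{proof}

\begin{lemma}\label{lem:codim}
Let $F$ be a $\bbQ$-flag with $p\leq e(m-1)$ members, let $B$ be opposite to $\rad F$, and let $\ell$ be any $K$-line. The elements of $\fu(\ell)$ preserving all members of $F$ and $B$ form a subspace of codimension at least $p$.
\end{lemma}

\begin{proof}
The flag $B$ gives a $K$-linear identification of $E$ with $\gr E=\bigoplus_i\cJ^iE/\cJ^{i+1}E$. Let $\cA\subset\End_K(E)$ be the image of $\cB$ acting on $\gr E$. It is a semisimple $\bbQ$-algebra, and it contains every element of $\cB$ that preserves $B$. The length of $E$ as an $\cA$-module equals its length as a $\cB$-module, which is at least $p+1$. It suffices to show that $V=\cA\cap\fu(\ell)$ has codimension at least $p$ in $\fu(\ell)$. This holds by assumption if $V=0$, so let $V\neq0$.

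The right ideal $\{\varphi\in\cA\mid\varphi E\subset\ell\}$ is generated by an idempotent $\pi$. We have $\pi E=\ell$ and $V=\pi\cA(1-\pi)$. The algebra $K_0=\pi\cA\pi$ embeds in $\End_K(\ell)=K$, so it is a field, of degree $e_0$ say. Hence $\pi$ is an idempotent of rank one in a simple factor $M_a(K_0)$ of $\cA$. It follows that $\dim V=(a-1)e_0$, and $a\geq2$.

The simple module $K_0^a$ occurs in $E$ with multiplicity $\dim_{K_0}\pi E=e/e_0$. These copies have total dimension $ae$. Counting the length of $E$ gives $p+1\leq e/e_0+e(m-a)$. Therefore
\[
\codim V=e(m-a)+(a-1)(e-e_0)\geq e(m-a)+\frac e{e_0}-1\geq p.\qedhere
\]
\end{proof}

\section{Finite orbits in essential complexes}\label{sec:main}

This section is devoted to the following stronger form of the lower bound in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:ess}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. Every $\Gamma$-essential complex of dimension less than $\nu$ has a finite orbit.
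\end{theorem}

We may pass to a subgroup of finite index. So we assume from now on that $\Gamma$ is a neat subgroup of $\SL_n(\cO)$ \cite[\S17]{Borel}. Let $G_1$ be its upper triangular subgroup. It is torsion-free and polycyclic, and $h(G_1)=\nu$. The theorem reduces to the following statement.

\begin{proposition}\label{prop:reduce}
Let $X$ be a $\Gamma$-essential complex without finite orbits, and assume $(K,n)\neq(\bbQ,2)$. There are a $G_1$-essential complex $Y$ with $\dim Y=\dim X$, an invariant subcomplex $Y'$, and an equivariant simplicial map from $Y'$ to a $G_1$-complex $J$, such that:
\begin{enumerate}
\item every simplex of $Y$ outside $Y'$ has trivial stabilizer in $G_1$;
\item the stabilizer $S<G_1$ of every $j$-simplex of $J$ satisfies $\nu-h(S)>j$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:reduce} $\Rightarrow$ Theorem~\ref{thm:ess}]
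If $(K,n)=(\bbQ,2)$, then $\nu=1$. An essential complex of dimension $0$ carries a non-zero invariant chain, so it has a finite orbit. In the other cases, suppose that $X$ is essential, has no finite orbit, and has dimension less than $\nu$. By (1) and Lemma~\ref{lem:poly}, $Y'$ is $G_1$-essential, hence so is $J$. By (2) and the same lemma, the empty subcomplex of $J$ is essential, which is absurd.
\end{proof}

We prove Proposition~\ref{prop:reduce} for $n\geq3$ in \S\S\ref{subsec:chain}--\ref{subsec:conclusion}, and for $n=2$ in \S\ref{subsec:hilbert}.

\subsection{A chain of parabolic subgroups}\label{subsec:chain}
Define intervals
\[
I_n=\{1,\dots,n\}\supset I_{n-1}=\{2,\dots,n\}\supset I_{n-2}=\{2,\dots,n-1\}\supset\dots\supset I_1
\]
by deleting the smallest and the largest element in turn. Let $Q_m<\SL_n(K)$ be the group of block upper triangular matrices with one diagonal block indexed by $I_m$ and all others of size one. Let $N_m$ be its unipotent radical. Let $Q_m^1\lhd Q_m$ be the subgroup where every diagonal block has determinant $1$, and put $G_m=\Gamma\cap Q_m$. We have
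\[
1=N_n\subset N_{n-1}\subset\dots\subset N_1=:N.
\]

Put $E_n=K^n$, and let $\ell_n$ be its first coordinate line. For $m<n$ put $E_m=N_m/N_{m+1}$. If $I_{m+1}=\{a,\dots,b\}$, then $E_m$ is the space of rows with entries in $\{a\}\times I_m$ if $a\notin I_m$, and the space of columns with entries in $I_m\times\{b\}$ if $b\notin I_m$. In both cases let $\ell_m\subset E_m$ be the line of the corner entry $(a,b)$.

Thus $\dim_KE_m=m$, and we have a representation $\rho_m\colon Q_m\to\GL(E_m)$. It is the standard one for $m=n$, and is given by conjugation for $m<n$. The following facts are read off from the matrices. The second is the reason for deleting from alternate ends.
\begin{enumerate}
\item[(a)] The map $\rho_m$ induces an isomorphism $Q_m^1/N_m\cong\SL(E_m)$.
\item[(b)] For $m\geq2$, the subgroup $Q_{m-1}^1<Q_m^1$ fixes $\ell_m$ pointwise, and $\rho_m$ maps $E_{m-1}=N_{m-1}/N_m$ isomorphically onto $U(\ell_m)$. In particular, $E_{m-1}$ and $E_m/\ell_m$ are dual representations of $Q_{m-1}^1$.
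\end{enumerate}

For $m\geq2$, the action of $G_m$ on $E_m$ is admissible. Indeed, the kernel of $G_m\to\PGL(E_m)$ lies in $G_1$. The image is arithmetic, and it is torsion-free because $\Gamma$ is neat.

For a subgroup $H<\Gamma$, put
\[
H_m=\rho_m(H\cap Q_m^1)<\SL(E_m).
\]
For $m<n$, let $A_m(H)\subset E_m$ be the $\bbQ$-span of the image of $H\cap N_m$. By (a) and (b), the isomorphism $E_{m-1}\cong\fu(\ell_m)$ restricts to
\begin{equation}\label{eq:A}
A_{m-1}(H)\cong\fu_{H_m}(\ell_m).
\end{equation}
Finally, for $1\leq m\leq n-1$, put
\[
\lambda_m(H)=
\begin{cases}
A_m(H)+W(H_m)&\text{if }m\geq3,\\
A_m(H)&\text{if }m\leq2.
\end{cases}
\]
The subspaces $A_m(H)$ and $\lambda_m(H)$ increase with $H$, and they are equivariant for conjugation by $G_m$. In particular, they are $H_m$-invariant.

\subsection{Labels of subgroups}\label{subsec:labels}
Let $H<\Gamma$ be a subgroup with no rich line in $K^n$. Its \emph{level} is the largest $m\leq n-1$ with $\lambda_m(H)\neq0$, or $0$ if there is none. The level increases with $H$. If $H$ has level $m$, then
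\[
H\cap N_{m+1}=1.
\]
If moreover $m\geq2$, then $W(H_{m+1})=0$, so $\codim A_m(H)\geq e$ by \eqref{eq:A}.

We attach to $H$ a label of one of four kinds. Labels of different kinds or levels are regarded as distinct.

\smallskip
\emph{Flag labels.} Suppose that $H$ has level $m=2$, or that it has level $m\geq3$ and $W(H_m)\neq E_m$. Its label is $\lambda_m(H)$. This subspace is non-zero and has codimension at least $e$, where for $m\geq3$ we use Lemma~\ref{lem:sum}.

\smallskip
\emph{Section labels.} Suppose that $H$ has level $m\geq3$ and $W(H_m)=E_m$. Then $H_m$ is arithmetic by Lemma~\ref{lem:gen}, and $A_m(H)=0$ by Lemma~\ref{lem:irred}. So $H\cap N_m=1$, and $\rho_m$ maps $H\cap Q_m^1$ isomorphically onto $H_m$. The label is the commensurability class of $H\cap Q_m^1$.

\smallskip
\emph{Unipotent labels.} Suppose that $H$ has level $1$. Then $H\cap N$ embeds in $E_1$ as a finitely generated subgroup spanning $A_1(H)$. The label is the commensurability class of $H\cap N$.

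\smallskip
\emph{Toral labels.} Suppose that $H$ has level $0$ and $H\cap G_1\neq1$. Since $H\cap N=1$, the group $H\cap G_1$ embeds in $(\cO^\times)^{n-1}$. In particular, it is abelian and $r\geq1$. The label is the decomposition of $K^n$ into the simultaneous generalized eigenspaces of $H\cap G_1$. There are at least two summands: if $g\in H\cap G_1$ has a single eigenvalue, then $g^n\in H\cap N$, so $g=1$.

\smallskip
Only the subgroups of level $0$ with $H\cap G_1=1$ remain without a label. The labelling is $G_1$-equivariant. The property of having a flag label of level $m$ is even $G_m$-invariant, and this label is $G_m$-equivariant.

\subsection{Counting labels}\label{subsec:count}
Consider a finite set of labelled subgroups, totally ordered by inclusion, and let $\Phi$ be the set of their labels. For $2\leq m\leq n-1$, the flag labels of level $m$ in $\Phi$ form a $\bbQ$-flag $F_m$ in $E_m$. Let $B_m$ be any flag opposite to $\rad F_m$.

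\begin{lemma}\label{lem:count}
The stabilizer $S<G_1$ of $(\Phi,B_2,\dots,B_{n-1})$ satisfies $\nu-h(S)\geq|\Phi|$.
\end{lemma}

\begin{proof}
Passing to a subgroup of finite index, we may assume that $S$ fixes each label in $\Phi$, and each summand of each toral label. Put $c_m=\codim A_m(S)$. Let $u$ be the corank of the image of $S$ in the abelian group $G_1/(G_1\cap N)$. By the additivity of the Hirsch length,
\begin{equation}\label{eq:hirsch}
\nu-h(S)=u+c_1+\dots+c_{n-1}.
\end{equation}
The character $\rho_1$ is trivial on $N$ and maps $G_1$ onto a subgroup of finite index in $\cO^\times$. Hence
\begin{equation}\label{eq:u}
u\geq r-\rank\rho_1(S).
\end{equation}

Let $p_m$ and $f_m$ be the numbers of flag labels and of section labels of level $m$ in $\Phi$. Let $q$ and $t$ be the numbers of unipotent and of toral labels. We have $p_m\leq e(m-1)$, since flag labels have codimension at least $e$. We have $f_1=f_2=0$, and $f_m\leq1$ because nested arithmetic groups are commensurable. Two nested subgroups of level $1$ have the same label exactly when they have the same space $A_1$. So $q\leq e$.

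By \eqref{eq:hirsch}, it suffices to prove that
\begin{align}
p_m+f_{m-1}&\leq c_{m-1}\qquad(2\leq m\leq n-1),\label{eq:low}\\
q+t+f_{n-1}&\leq c_{n-1}+u.\label{eq:top}
\end{align}
We will use the following observation.

\smallskip
$(*)$ \emph{Let $\Sigma<Q_m$ with $\Sigma\cap N_m=1$. If $g\in N_m$ commensurates $\Sigma$, then $g$ centralizes a subgroup of finite index in $\Sigma$.}

\smallskip\noindent
Indeed, for $x\in\Sigma\cap g^{-1}\Sigma g$ we have $gxg^{-1}x^{-1}\in\Sigma\cap N_m$.

Suppose that $H$ in our chain has a section label of level $m$. By $(*)$, applied to $\Sigma=H\cap Q_m^1$, the image in $E_m$ of any element of $S\cap N_m$ is fixed by an arithmetic subgroup of $\SL(E_m)$. So this image is zero. Thus
\begin{equation}\label{eq:section}
f_m=1\quad\Longrightarrow\quad c_m=em.
\end{equation}

\emph{Proof of \eqref{eq:low}.} The group $\rho_m(S)$ preserves $F_m$ and $B_m$. By \eqref{eq:A} and Lemma~\ref{lem:codim}, $c_{m-1}\geq p_m$. This settles the case $f_{m-1}=0$.

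Now let $H$ in the chain have a section label of level $m-1$. The subgroups of level $m$ in the chain contain $H$. So the members of $F_m$ are invariant under $\rho_m(H\cap Q_{m-1}^1)$. By (b), this group acts on $E_m/\ell_m$ through an arithmetic group. By Lemma~\ref{lem:irred}, each member of $F_m$ maps to zero or onto $E_m/\ell_m$. Add $0$ and $E_m$ to $F_m$ to get a chain with $p_m+1$ steps. Each step changes either the image in $E_m/\ell_m$, which happens at most once, or the intersection with $\ell_m$, which happens at most $e$ times. Using $m\geq4$ and \eqref{eq:section}, we get
\[
p_m+1\leq e+1\leq e(m-1)=c_{m-1}.
\]

\emph{Proof of \eqref{eq:top}.} The toral labels refine one another, so if $t\geq1$ the finest has at least $t+1$ summands. By \eqref{eq:A} and Lemma~\ref{lem:decomp},
\begin{equation}\label{eq:toral}
c_{n-1}\geq et.
\end{equation}
Suppose that $H$ in the chain has level $1$, and pick $1\neq x\in H\cap N$. As $n\geq3$, we have $H\cap N_{n-1}=1$. So $\rho_{n-1}(x)$ is a non-trivial unipotent element. Its fixed space is a proper $K$-subspace of $E_{n-1}$, and it is also the fixed space of each non-trivial power. By $(*)$, applied to $\Sigma=H\cap N$, this subspace contains $A_{n-1}(S)$. Thus
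\begin{equation}\label{eq:unip}
q\geq1\quad\Longrightarrow\quad c_{n-1}\geq e.
\end{equation}

Assume that $t=0$. If $f_{n-1}=0$, then \eqref{eq:top} follows from \eqref{eq:unip} and $q\leq e$. If $f_{n-1}=1$, then $q+1\leq e+1\leq e(n-1)=c_{n-1}$.

Assume that $t\geq1$. Then $r\geq1$, so $e\geq2$. We claim that $q-u\leq e-1$. This is clear unless $q=e$. In that case one of the spaces $A_1(H)$ is a $\bbQ$-line, which $S$ preserves. Then $\rho_1(S)\subset\{\pm1\}$, and $u\geq r\geq1$ by \eqref{eq:u}. This proves the claim. If $f_{n-1}=0$, we get
\[
q-u+t\leq e-1+t\leq et\leq c_{n-1}.
\]
If $f_{n-1}=1$, we use $t\leq n-1$ to get
\[
q-u+t+1\leq e+n-1\leq e(n-1)=c_{n-1}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}\label{subsec:conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:reduce} for $n\geq3$]
By Corollary~\ref{cor:remove}, we may assume that $X$ is nested and that no vertex stabilizer has a rich line. For a simplex $\sigma$ of $X$, let $\Phi(\sigma)$ be the set of labels of the stabilizers of its vertices. Let $F_m(\sigma)$ be the flag formed by the flag labels of level $m$ in $\Phi(\sigma)$.

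We regard $F_m$ as a function on the vertices of the barycentric subdivision of $X$. It is $G_m$-equivariant, and for adjacent vertices one value is a subflag of the other. Start with this subdivision, and for $m=n-1,\dots,2$ in turn do the following: restrict the action to $G_m$, pull $F_m$ back to the current complex, and apply Corollary~\ref{cor:Qsplit}. The result is a complex $Y$ of dimension $\dim X$ which is $G_2$-essential, hence $G_1$-essential.

Explicitly, a vertex of $Y$ is a tuple $(\sigma,B_2,\dots,B_{n-1})$ with $B_m$ opposite to $\rad F_m(\sigma)$. A simplex of $Y$ lies above a chain $\sigma_0\subsetneq\dots\subsetneq\sigma_i$, and two of its vertices have the same entry $B_m$ whenever they have the same flag $F_m$.

Let $Y'$ be the full subcomplex spanned by the tuples for which the stabilizer of every vertex of $\sigma$ has a label. A subgroup without a label meets $G_1$ trivially. So the stabilizer in $G_1$ of a simplex outside $Y'$ is finite, hence trivial. This proves~(1).

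On the vertices of $Y'$ define the $G_1$-equivariant map
\[
\psi(\sigma,B_2,\dots,B_{n-1})=(\Phi(\sigma),B_2,\dots,B_{n-1}).
\]
Let $J$ be the complex whose simplices are the images of the simplices of $Y'$. Consider a $j$-simplex of $J$, say the image of a simplex above $\sigma_0\subsetneq\dots\subsetneq\sigma_i$. Two vertices of the latter with the same set $\Phi$ have the same image under $\psi$. The sets $\Phi(\sigma_0)\subset\dots\subset\Phi(\sigma_i)$ are non-empty, so $j+1\leq|\Phi(\sigma_i)|$. The stabilizer $S$ of the $j$-simplex has a subgroup of finite index that fixes the image of the vertex above $\sigma_i$. By Lemma~\ref{lem:count},
\[
\nu-h(S)\geq|\Phi(\sigma_i)|\geq j+1.
\]
This proves (2).
\end{proof}

\subsection{Hilbert modular groups}\label{subsec:hilbert}

\begin{proof}[Proof of Proposition~\ref{prop:reduce} for $n=2$]
Here $K\neq\bbQ$ is totally real, so $r=e-1\geq1$. Call a line $\ell\subset K^2$ rich for $H$ if $\fu_H(\ell)=\fu(\ell)$. Since $\cO^\times$ is infinite, the groups $x_{12}(a\cO)$ and $x_{21}(a\cO)$ generate a subgroup of finite index in $\SL_2(\cO)$ for every integer $a\geq1$ \cite{Vaserstein,Liehl}. So Lemma~\ref{lem:gen} holds with this definition, and the proof of Corollary~\ref{cor:remove} applies unchanged.

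In \S\ref{subsec:labels} only the levels $0$ and $1$ occur, and $A_1(H)\neq E_1$ because $H$ has no rich line. The argument of \S\ref{subsec:conclusion} goes through, with no further splitting, once we know Lemma~\ref{lem:count}. In the notation of its proof, we need $q+t\leq c_1+u$. We have $t\leq c_1$ by \eqref{eq:toral}. Let $K_0\subset K$ be the field generated by $\rho_1(S)$, and let $e_0$ be its degree. The $q$ spaces $A_1(H)$ form a chain of proper non-zero $K_0$-subspaces of $E_1\cong K$. By Dirichlet's unit theorem, $\rank\rho_1(S)\leq e_0-1$. Hence, by \eqref{eq:u},
\[
q\leq\frac e{e_0}-1\leq e-e_0\leq u.\qedhere
\]
\end{proof}

\section{Geometric applications}\label{sec:appl}

We now deduce the statements of the introduction. Theorem~\ref{thm:SLnZ} is the case $K=\bbQ$ of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A $k$-acyclic complex is essential. So Theorem~\ref{thm:ess} gives the first assertion, and $d(\Gamma)\geq\nu$. By Lacoste's theorem \cite{Lacoste}, a lattice in the isometry group of a symmetric space of non-compact type acts properly on a contractible CW complex whose dimension is its virtual cohomological dimension. Such a complex is equivariantly homotopy equivalent to a simplicial complex of the same dimension. We apply this to the quotient of $\Gamma$ by its finite center. All orbits of the resulting action are infinite, so $d(\Gamma)\leq\nu$.
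\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
The components of the preimages of the given sets form an indexed open cover of the universal cover $\tilde M$. Its nerve $X$ is a $\Gamma$-complex of dimension less than $\nu$. The vertex stabilizers are the conjugates of the images of the groups $\pi_1(U)$. A partition of unity on $M$ gives an equivariant map $\tilde M\to|X|$. The singular chains of $\tilde M$ form a free resolution of $k$, and the singular and simplicial chains of $X$ are related by natural quasi-isomorphisms. So $X$ is $\Gamma$-essential. By Theorem~\ref{thm:ess}, some vertex stabilizer has finite index.
\end{proof}

\begin{remark}\label{rem:scope}
Theorem~\ref{thm:main} fails for $n=2$ and imaginary quadratic $K$. A torsion-free $\Gamma$ is then the fundamental group of an orientable cusped hyperbolic $3$-manifold, so it maps onto $\bbZ$. Hence $d(\Gamma)=1$, whereas $\nu=2$. We do not settle the remaining case of $\SL_2$, where $K$ has a complex place and $\cO^\times$ is infinite. Nor do we determine $d(\Gamma)$ for other lattices. The proof depends on unipotent subgroups and says nothing about cocompact lattices.
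\end{remark}

\end{document}
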